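\documentclass[letterpaper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fF}{\mathfrak{F}}

\title{Monge--Amp\`ere measures of continuous potentials\\
  determine the K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

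\begin{document}
\maketitle

\begin{abstract}
  On a compact K\"ahler manifold of dimension at least two, we prove
  that the Monge--Amp\`ere measure of a Baire generic continuous
  potential in a K\"ahler class has an unbounded potential in every
  K\"ahler class not proportional to the given one. The measure even
  determines the corresponding current locally, among all closed
  positive currents with continuous potentials. Hence the
  Monge--Amp\`ere measures of continuous semipositive metrics on an
  ample line bundle never form a convex set, and this set determines
  the numerical class of the bundle up to scale. A conjecture of
  S.-W.~Zhang predicts a convex set independent of the bundle. The
  proof inserts pieces of the Poincar\'e polydisc along highly
  ramified curves.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and statement of the results}

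Let $X$ be a compact connected K\"ahler manifold of dimension $n$, and
let $\omega$ be a K\"ahler form with class $\alpha$. By
\cite{GZ,Dinew-u}, a probability measure $\mu$ which does not charge
pluripolar sets can be written as
\begin{equation}\label{eq:MA}
  \mu=(\omega+\ddc\psi)^n/\alpha^n
\end{equation}
for an $\omega$-plurisubharmonic function $\psi$ of full
Monge--Amp\`ere mass, unique up to a constant. We call $\psi$ the
\emph{potential of $\mu$ in $\alpha$}. When $\alpha=c_1(L)$ and $\mu$
has finite energy, $\psi$ is the extremum of a functional built from
the metric on the Deligne pairing $\langle L,\dots,L\rangle$, see
\cite{BBGZ,Zhang}.

The known regularity theory for~\eqref{eq:MA} makes no distinction
between K\"ahler classes. The potential is smooth if $\mu$ is a smooth
volume form \cite{Yau}, and continuous if $\mu$ has an $L^p$ density
with $p>1$ \cite{K98}. If it has finite energy in one K\"ahler class,
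it has finite energy in all of them \cite{DiNezza}. The same holds for
H\"older continuity \cite{DDGHKZ,DN}.

Boundedness and continuity lie between the last two properties. Denote
by $\cM_c(\alpha)\subset\cM_b(\alpha)$ the sets of measures whose
potential in $\alpha$ is continuous, resp.\ bounded. In his study of
heights of nef line bundles, S.-W.~Zhang extends the H\"older result
to discretely valued fields \cite[Theorem~B]{Zhang} and conjectures
its analogue for continuous metrics \cite[Conjecture~3.2.1]{Zhang}.
Namely, for $X$ projective and any ample $L$, the set $\cM_c(c_1(L))$
should consist of all probability measures dominated by a positive
linear combination of products $c_1(\bar L_1)\dotsm c_1(\bar L_n)$,
where the $\bar L_i$ are ample bundles with continuous semipositive
metrics. In particular it should be convex and independent of~$L$.

One is thus led to ask how much $\cM_c(\alpha)$ and $\cM_b(\alpha)$
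depend on $\alpha$. They are obviously unchanged when $\alpha$ is
rescaled. We show that for $n\geq2$ there is no other coincidence:
\begin{equation}\label{eq:main}
  \cM_c(\alpha)\subset\cM_b(\beta)
  \quad\Longleftrightarrow\quad
  \text{$\alpha$ and $\beta$ are proportional.}
\end{equation}

More precisely, we construct a dense $G_\delta$ set $\cG$ of
continuous $\omega$-plurisubharmonic functions, some of which have
absolutely continuous Monge--Amp\`ere measure. Fix $\psi\in\cG$ and
put $\omega_\psi=\omega+\ddc\psi$. Theorem~\ref{thm:order} states that
a real $(1,1)$-class $\beta$ contains a positive current $S$ with
bounded potentials and $S^n\geq\omega_\psi^n$ if and only if
$\beta-\alpha$ contains a positive current with bounded potentials. It
follows that the single measure $\omega_\psi^n/\alpha^n$ has an
unbounded potential in \emph{every} K\"ahler class off the ray of
$\alpha$ (Theorem~\ref{thm:class}).

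For continuous potentials the rigidity is local.
Theorem~\ref{thm:local} states that if a closed positive current $S$
on an open subset of $X$ has continuous potentials, then
\begin{equation*}
  S^n\geq\omega_\psi^n\ \Longrightarrow\ S\geq\omega_\psi\,,
  \qquad
  S^n=\omega_\psi^n\ \Longrightarrow\ S=\omega_\psi\,.
\end{equation*}
The same theorem shows that $\cM_c(\alpha)$ is never convex. Thus
Zhang's conjecture fails for every polarized complex manifold of
dimension at least two, including those of Picard number one
(Corollary~\ref{cor:convex}).

The closest earlier work concerns subsolutions. Ko\l odziej proved
that a Dirichlet problem with a bounded subsolution has a bounded
solution \cite{K95}, and asked about the continuous case, see
\cite{DGZ}. Ko\l odziej and Nguyen \cite{KN} obtained continuity under
a Dini condition. A subsolution theorem on $X$ would imply
independence of the class, so it is incompatible
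with~\eqref{eq:main}. Statement~\eqref{eq:main} is stronger than the
failure of such a theorem, since the measure is kept fixed and only
the class changes.

All the results come from one linear statement,
Theorem~\ref{thm:linear}. Roughly, it says that for $\psi\in\cG$ a
function which is subharmonic for $\omega_\psi$ satisfies the sub-mean
value inequality on every analytic disc. To achieve this for a given
disc, we pass to a highly ramified cover of it, on which the potential
of $\omega$ is uniformly close to that of a small multiple of the
hyperbolic metric. A small change of potential then makes the metric,
on part of a thin tube about the cover, exactly a product of
hyperbolic metrics, and there an explicit barrier is available. Thin
tubes about ramified curves go back to Wermer \cite{Wermer}. To pass
from discs to cohomology classes we use Poletsky's theory of discs
\cite{Poletsky,Rosay}, in the form given by Magn\'usson \cite{Mag}.

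\subsection{Organization}

Section~\ref{sec:discs} contains the facts about analytic discs that
we need, and section~\ref{sec:hyp} the approximation by hyperbolic
metrics. The main construction is carried out in
section~\ref{sec:poincare}. In section~\ref{sec:generic} we define
$\cG$ and prove the linear statement. The main results are deduced in
sections~\ref{sec:class} and~\ref{sec:local}.

\subsection{Conventions and notations}

From now on $n\geq2$. We set
$\ddc=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$, so that
$\ddc\log\abs z$ is the unit mass at $0\in\CC$. The disc
$\{\abs z<r\}$ is $D_r$, with $D=D_1$, and $P_r=D_r\times D^{n-1}$.
Lebesgue measure on $\CC^n$ is $dV$.

We abbreviate plurisubharmonic to psh. A function is quasi-psh if it
is locally the sum of a psh function and a smooth one. If $\gamma$ is
a smooth closed real $(1,1)$-form, a quasi-psh $u$ is $\gamma$-psh
when $\gamma_u=\gamma+\ddc u\geq0$. Products of currents with locally
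bounded potentials are those of Bedford and Taylor \cite{BT}. The
lower and upper semicontinuous envelopes of a bounded function $w$ are
$w_*$ and $w^*$.

We write $\cH(\omega)$ for the smooth functions $\psi$ on $X$ with
$\omega_\psi>0$, and $\cC(\omega)$ for the continuous $\omega$-psh
functions. The latter space is complete for the uniform distance, and
$\cH(\omega)$ is dense in it by Richberg's theorem
\cite[I.5.21]{Dem}.

For $\tau>0$ we denote by $M_\tau(t_1,\dots,t_k)$ the regularized
maximum \cite[I.5.18]{Dem}. It lies between $\max t_i$ and
$\max t_i+\tau$, and $M_\tau(t)=t$. An argument lying at least $2\tau$
below another one may be deleted. If the $\psi_i$ are smooth with
$\omega_{\psi_i}>0$, the same is true of
$M_\tau(\psi_1,\dots,\psi_k)$.

\section{Analytic discs}\label{sec:discs}

\subsection{Discs and charts}

A \emph{disc} in $X$ is a holomorphic map $f$ from a neighborhood of
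$\bar D$ to $X$. For a function $u$ and a smooth closed real
$(1,1)$-form $\gamma$ we put
\begin{equation*}
  \langle u\rangle_f=\frac1{2\pi}\int_0^{2\pi}u(f(e^{it}))\,dt\,,
  \qquad
  I_f(\gamma)=\int_D\log\frac1{\abs z}\;f^*\gamma\,.
\end{equation*}
For smooth $u$, Jensen's formula reads
$I_f(\ddc u)=\langle u\rangle_f-u(f(0))$. For $\gamma$-psh $u$ it
gives
\begin{equation}\label{eq:jensen}
  u(f(0))\leq\langle u\rangle_f+I_f(\gamma)\,.
\end{equation}

\begin{definition}\label{def:chart}
  A \emph{chart of radius $r>1$} is a holomorphic immersion $F$ of a
  neighborhood of $\bar P_r$ into $X$, whose \emph{axis}
  $z\mapsto F(z,0)$ is injective on $D_r\setminus Z_0$ for some finite
  set $Z_0\subset D_r\setminus\{0\}$.
\end{definition}

\begin{lemma}\label{lem:charts}
  There is a countable family $\fF$ of charts with the following
  property. If $V\subset X$ is open and $f$ is a disc with
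  $f(\bar D)\subset V$, then for some $r>1$ there are charts
  $F_j\in\fF$ of radius $r$, with $F_j(\bar P_r)\subset V$, whose axes
  converge to $f$ uniformly on $\bar D_r$.
\end{lemma}
\begin{proof}
  We use Royden's theorem \cite{Royden}: a holomorphic immersion of a
  neighborhood of a closed disc into a complex manifold extends to an
  equidimensional immersion of a neighborhood of a closed polydisc.

  Choose $1<r<r'$, with $r$ rational, such that $f$ is defined near
  $\bar D_{r'}$ and maps it into $V$. Royden's theorem, applied to the
  graph of $f$ in $\CC\times X$, gives a submersion $G$ from a
  neighborhood of $\bar D_{r'}\times\bar D^n$ to $X$ with
  $G(z,0)=f(z)$. For small $a,b\in\CC^{n+1}$ put
  $f_{a,b}(z)=G((z,0)+a+zb)$, $z\in D_{r'}$. As functions of $(a,b)$,
  the $1$-jet of $f_{a,b}$ at $z$ is a submersion to $TX$, and
  $(f_{a,b}(z),f_{a,b}(z'))$ is a submersion to $X\times X$ for
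  $z\neq z'$. The zero section and the diagonal have codimension
  $n\geq2$. By parametric transversality, for almost all $(a,b)$ the
  map $f_{a,b}$ is an immersion, the pairs $z\neq z'$ with the same
  image form a discrete set, and no such pair has $z=0$. These pairs
  cannot accumulate on the diagonal, so finitely many lie in
  $\bar D_r\times\bar D_r$. By Royden's theorem again, $f_{a,b}$ is
  the axis of a chart of radius $r$.

  For each rational $r>1$ the axes of charts of radius $r$ form a
  subspace of the separable metric space $C^0(\bar D_r,X)$. Choose a
  countable dense set of them and one chart $F$ for each, and let
  $\fF$ consist of all the maps $F(z_1,z_2/m,\dots,z_n/m)$ with $m$ a
  positive integer.
\end{proof}

\subsection{Discs and positivity}

Let $\gamma$ be a smooth form representing a K\"ahler class, and let
$\phi$ be continuous on $X$. The largest $\gamma$-psh function
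$P_\gamma(\phi)$ below $\phi$ is given by
\begin{equation}\label{eq:poletsky}
  P_\gamma(\phi)(x)
  =\inf\bigl\{\langle\phi\rangle_f+I_f(\gamma):f(0)=x\bigr\}\,.
\end{equation}
For positive $\gamma$ this is the main theorem of \cite{Mag}. Jensen's
formula shows that it persists when $\gamma$ is changed within its
class.

\begin{lemma}\label{lem:positivity}
  Let $\gamma$ be a smooth closed real $(1,1)$-form on $X$. If there
  is a constant $C$ with $I_f(\gamma)\geq-C$ for all discs $f$, then
  there is a bounded $\gamma$-psh function on $X$.
\end{lemma}
\begin{proof}
  Let $t_0$ be the infimum of the $t\geq0$ for which the class of
  $\gamma+t\omega$ is K\"ahler. If $t>t_0$ and $\phi$ is continuous
  and $t\omega$-psh, then \eqref{eq:jensen} and~\eqref{eq:poletsky}
  give
  \begin{equation}\label{eq:sandwich}
    \phi-C\leq P_{\gamma+t\omega}(\phi)\leq\phi\,.
  \end{equation}
  If $t_0=0$, the functions $P_{\gamma+t\omega}(0)$ decrease, as
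  $t\downarrow0$, to a $\gamma$-psh function with values in $[-C,0]$.

  Suppose $t_0>0$. Let $Y\subset X$ be an irreducible analytic subset
  of dimension $d\geq1$, and let $x\in Y$. There is a $t_0\omega$-psh
  function $\phi$, smooth off $x$ and equal to $c\log\abs z$ in
  coordinates centered at $x$, with $c>0$. For $t>t_0$,
  apply~\eqref{eq:sandwich} to $\max(\phi,-m)$ and let $m\to\infty$.
  We obtain a $(\gamma+t\omega)$-psh function $v$ with
  $\phi-C\leq v\leq\phi$. Since $v$ has an isolated pole, the positive
  measure $(\gamma+t\omega+\ddc v)^d\wedge[Y]$ is well defined, and
  its mass at $x$ is at least $c^d$ \cite[III.4 and III.7.9]{Dem}.
  Hence $\int_Y(\gamma+t\omega)^d\geq c^d$ for $t>t_0$, and by
  continuity for $t=t_0$.

  By the criterion of Demailly and P\u aun \cite[Theorem~4.2]{DP},
  positivity of these integrals for all $Y$ and all $t\geq t_0$
  implies that the class of $\gamma+t_0\omega$ is K\"ahler. As the
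  K\"ahler cone is open, this contradicts the definition of $t_0$.
\end{proof}

\section{Hyperbolic metrics on ramified covers}\label{sec:hyp}

In this section $\rho$ is a smooth strictly subharmonic function near
$\bar D_r$. We denote by
\begin{equation*}
  a(\zeta)=-\log(1-\abs\zeta^2)\,,\qquad\zeta\in D\,,
\end{equation*}
the potential of the Poincar\'e metric.

\subsection{The branch points}

Let $\nu$ be the restriction of $\ddc\rho$ to $D_r$, and put
$\rho_0(z)=\int\log\abs{z-q}\,d\nu(q)$. Then $\rho_0-\rho$ is harmonic
on $D_r$.

\begin{lemma}\label{lem:points}
  There are $c>0$ and, for small $\eps>0$, nonempty finite sets
  $Z_\eps\subset D_r$ with mutual distances at least
  $\ell=c\sqrt\eps$, such that
  \begin{equation*}
    \rho_\eps(z)=\frac\eps2\,
    \sideset{}{'}\sum_{q\in Z_\eps}\log\abs{z-q}
  \end{equation*}
  converges to $\rho_0$ uniformly on $D_r$ as $\eps\to0$. The prime
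  indicates that one point nearest to $z$ is omitted.
\end{lemma}
\begin{proof}
  Cut the plane into squares of side $\eps^{1/4}$. In the interior of
  each square $Q\subset D_r$ pick $\lfloor2\nu(Q)/\eps\rfloor$ points
  of the lattice $\ell\ZZ^2$. This is possible for small $c$, because
  $\nu$ has bounded density. The measures $\frac\eps2\sum_q\delta_q$
  converge weakly to $\nu$.

  Fix $0<t<1$ and replace the kernel $\log\abs{z-q}$ by
  $\log\max(\abs{z-q},t)$. For the new kernel the convergence is
  uniform, by equicontinuity. The replacement changes $\rho_0$ by
  $O(t^2)$. It changes $\rho_\eps(z)$ by
  $\frac\eps2\int_0^tN(x)\,dx/x$, where $N(x)$ counts the points of
  the primed sum within distance $x$ of $z$. We have $N(x)=0$ for
  $x<\ell/2$, and $N(x)=O(x^2/\ell^2)$ for $x\geq\ell/2$. So this
  change is also $O(t^2)$, uniformly in $z$ and $\eps$. Now let
  $t\to0$.
\end{proof}

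\subsection{The uniformizing map}

\begin{proposition}\label{prop:hyp}
  For small $\eps>0$ there are a holomorphic map $B\colon D\to\CC$
  with $B(1/e)=0$, and a harmonic function $h$ on $B^{-1}(D_r)$, such
  that
  \begin{equation*}
    \eta_0(\eps)=\sup_{B^{-1}(D_r)}\abs{\rho\circ B+h-\eps a}
  \end{equation*}
  tends to zero with $\eps$.
\end{proposition}
\begin{proof}
  We may assume $\ell\leq1$. The double cover
  \begin{equation*}
    Y=\Bigl\{(z,s)\in D_{r+1}\times\CC:
    s^2=\prod_{q\in Z_\eps}(z-q)\Bigr\}
  \end{equation*}
  is a connected hyperbolic Riemann surface. Let
  $\zeta\mapsto(B(\zeta),s(\zeta))$ be a universal covering $D\to Y$
  with $B(1/e)=0$. The form $dz/s$ is holomorphic and has no zeros on
  $Y$, so $\log\abs{B'/s}$ is harmonic on $D$.

  Suppose $z=B(\zeta)\in D_r\setminus Z_\eps$. Let $q\in Z_\eps$ be
  nearest to $z$, and put $d=\abs{z-q}\leq2r$. We claim that
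  \begin{equation}\label{eq:schwarz}
    \frac{\ell}{2\sqrt{2r}}\,\sqrt d
    \leq(1-\abs\zeta^2)\abs{B'(\zeta)}
    \leq2\sqrt{2r+1}\,\sqrt d\,.
  \end{equation}
  All zeros of $B-q$ are double, so $B-q=(2r+1)g^2$ for a holomorphic
  $g\colon D\to D$. The Schwarz--Pick lemma for $g$ gives the upper
  bound.

  If $d\geq\ell/2$, then $B$ has an inverse branch on the disc of
  radius $\ell/2$ about $z$, taking $z$ to $\zeta$. The Schwarz--Pick
  lemma for this branch gives
  $(1-\abs\zeta^2)\abs{B'(\zeta)}\geq\ell/2$. If $d<\ell/2$, consider
  the part of $Y$ over the disc of radius $\ell$ about $q$. It is a
  disc with coordinate $t\in D$, where $z=q+\ell t^2$. Lifting it to
  the universal cover through $\zeta$, we get
  $(1-\abs\zeta^2)\abs{B'(\zeta)}\geq2\ell\abs t(1-\abs t^2)
  \geq\sqrt{\ell d}$. This proves~\eqref{eq:schwarz}.

  Taking logarithms in~\eqref{eq:schwarz}, and using
  $\eps\log\abs s-\frac\eps2\log d=\rho_\eps(z)$, we find
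  \begin{equation*}
    \eps a=\eps\log\abs{B'/s}+\rho_\eps\circ B+O(\eps\log(1/\eps))\,.
  \end{equation*}
  By Lemma~\ref{lem:points} we may take
  $h=\eps\log\abs{B'/s}+(\rho_0-\rho)\circ B$. The estimate extends to
  $B^{-1}(Z_\eps)$ by continuity.
\end{proof}

\section{Poincar\'e regions in a K\"ahler class}\label{sec:poincare}

This section is devoted to the proof of the following statement.

\begin{proposition}\label{prop:key}
  Let $\omega$ be any K\"ahler form on $X$, let $F$ be a chart of
  radius $r$, and let $k,\delta>0$. Let $g_-,g_+$ be continuous
  functions on $\bar P_r$ such that
  \begin{equation}\label{eq:violate}
    g_-(0)>\frac1{2\pi}\int_0^{2\pi}g_+(e^{it},0)\,dt\,.
  \end{equation}
  Then there is $\psi\in\cH(\omega)$ with the following properties.
  \begin{enumerate}
  \item $\abs\psi<\delta$, and $\psi$ is constant outside a compact
    set of $\omega^n$-measure less than $\delta$.
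  \item No measurable function $w$ on $P_r$ satisfies both
    \begin{equation}\label{eq:forbidden}
      g_-\leq w\leq g_+\ \text{ a.e.}\,,\qquad
      \ddc w\wedge F^*\omega_\psi^{n-1}\geq-k\,dV\,.
    \end{equation}
  \end{enumerate}
\end{proposition}

After fixing some preliminary data we choose four parameters, in this
order: $\eps$ small, $\kappa$ small, $p$ small, and $T$ large. Each
may depend on the preceding ones.

\subsection{An embedded chart}\label{sec:embedded}

Let $Z_0$ be as in Definition~\ref{def:chart}. By~\eqref{eq:violate}
there is a harmonic polynomial which exceeds $g_+(\cdot,0)$ on the
unit circle and is less than $g_-(0)$ at the origin. Adding a small
positive multiple of $\sum_{q\in Z_0}\log(2r/\abs{z-q})$, we obtain a
harmonic function $H$ on $\CC\setminus Z_0$ with the same two
properties, which tends to $+\infty$ at $Z_0$. Put
\begin{equation*}
  m=g_-(0)-H(0)>0\,.
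\end{equation*}
Remove from $D$ small closed discs about the points of $Z_0$, so that
the remaining open set $\Sigma_0$ contains $0$ and $H>g_+(\cdot,0)$ on
$\partial\Sigma_0$. Choose an open set $\Sigma$ with
$\bar\Sigma_0\subset\Sigma\Subset D_r\setminus Z_0$. We regard $H$ as
a function of the first coordinate $z_1$ on $\CC^n$.

The map $F$ is a local biholomorphism, injective on the compact set
$\bar\Sigma\times\{0\}$. For small $r_0\in(0,1)$ it is therefore
injective on $U=\Sigma\times D_{r_0}^{n-1}$, and we identify $U$ with
its image in $X$. Decreasing $r_0$, we may assume that
$\int_U\omega^n<\delta$ and
\begin{equation}\label{eq:H}
  H>g_+\quad\text{on }\partial\Sigma_0\times D_{r_0}^{n-1}\,.
\end{equation}
Fix a smooth function $\chi\colon X\to[-1,1]$, equal to $-1$ near
$\bar\Sigma_0\times\{0\}$ and to $1$ outside a compact subset of $U$.
Fix a smooth $\Phi$ near $\bar P_r$ with $\ddc\Phi=F^*\omega$, and set
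\begin{equation*}
  A=1+\sup_{\bar\Sigma_0\times\bar D^{n-1}}\abs{g_+-H}\,,\qquad
  C_0=1+\sup_{\bar P_r}\abs\Phi\,,\qquad
  R=\frac{8A(C_0+1)}{m}\,.
\end{equation*}

\subsection{The tube}

Let $B$ and $h$ be given by Proposition~\ref{prop:hyp} for
$\rho=\Phi(\cdot,0)$, and put
\begin{equation*}
  \eta=\eta_0(\eps)+\eps^{1/4}\,,\qquad
  \Lambda=\eps^{-3/4}\,,\qquad K=R/\eps\,.
\end{equation*}
Thus $\eps\Lambda\leq\eta$, while $\eta$ and $K/\Lambda^2$ tend to
zero with $\eps$. We fix $\eps<1$ so small that
\begin{equation}\label{eq:eps}
  13\eta<\min(\delta,1)\,,\qquad
  12\eta\chi\in\cH(\omega)\,,\qquad
  A\Bigl(\frac{4n(K+1)}{\Lambda^2}+2e^{-\Lambda}\Bigr)<\frac m4\,.
\end{equation}

The disc $\Delta=\{\zeta\in D:\eps a(\zeta)<R+1\}$ is relatively
compact in $D$. Given $0<\kappa<r_0$, choose a polynomial $Q$ with
$\abs{Q-B}<\kappa$ on $\Delta$. The functions
\begin{equation*}
  \zeta=z_2/\kappa\,,\qquad\xi_2=z_1-Q(\zeta)\,,\qquad
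  \xi_j=z_j\quad(3\leq j\leq n)
\end{equation*}
are global coordinates on $\CC^n$. With $\xi=(\xi_2,\dots,\xi_n)$,
define the tube
\begin{equation*}
  N=\{z\in U:\zeta\in\Delta,\ \abs\xi<\kappa\}\,.
\end{equation*}
On $N$ we have $\abs{z_1-B(\zeta)}<2\kappa$, and $\abs{z_j}<\kappa$
for $j\geq2$. Hence, for small $\kappa$, we have $B(\zeta)\in D_r$ on
$N$, the function $h=h(\zeta)$ is pluriharmonic there, and
\begin{equation}\label{eq:close}
  \abs{\Phi+h-\eps a(\zeta)}\leq\eta\quad\text{on }N\,.
\end{equation}
We also take $\kappa$ so small that $\chi=-1$ on
$\bar\Sigma_0\times D_\kappa^{n-1}$, that
$D_{2\kappa}\subset\Sigma_0$, and that
\begin{equation}\label{eq:start}
  g_--H>m/2\quad\text{on }D_{2\kappa}\times D_\kappa^{n-1}\,.
\end{equation}

\subsection{The Poincar\'e potential}

For $T>0$ consider the following positive pluriharmonic functions on
$\{0<\abs\zeta<1,\ 0<\abs{\xi_j}<1\}$:
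\begin{equation*}
  y_1=\tfrac12e^{-K}-\log\abs\zeta\,,\qquad
  y_j=e^{-2\Lambda}y_1-\frac{\log\abs{\xi_j}}{T}
  \quad(2\leq j\leq n)\,.
\end{equation*}
Put
\begin{equation*}
  a_j=-\log y_j\,,\qquad
  \Psi=\frac\eps n\,(a_1+\dots+a_n)\,.
\end{equation*}
The forms $\partial a_1,\dots,\partial a_n$ are linearly independent
at every point, and
\begin{equation}\label{eq:coframe}
  \partial\bar\partial a_j=\partial a_j\wedge\bar\partial a_j\,.
\end{equation}
So $\ddc\Psi$ is a K\"ahler form, locally a product of hyperbolic
metrics. The $a_j$ are bounded above, and $\Psi$ tends to $-\infty$
along $\{\zeta\xi_2\dotsm\xi_n=0\}$.

Since $1-\abs\zeta^2\leq2y_1$ and $\log2\leq\Lambda$, we have
\begin{equation}\label{eq:upper}
  a_1\leq\min(a,K)+\log2\,,\qquad a_j\leq a_1+2\Lambda\,,\qquad
  \Psi\leq\min(\eps a,R)+3\eta\,.
\end{equation}
A matching lower bound holds on the open set
\begin{equation*}
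  \Omega=\bigl\{z_1\in\Sigma_0\,,\ -\Lambda<a_1<K\,,\
  \abs{a_j-a_1}<\Lambda\ \text{ for }2\leq j\leq n\bigr\}\,.
\end{equation*}
Indeed, on $\Omega$ we have $y_1\geq e^{-K}$, so
$-\log\abs\zeta\geq y_1/2$ and
$1-\abs\zeta^2\geq1-e^{-y_1}\geq y_1/(1+y_1)$. Therefore
\begin{equation}\label{eq:lower}
  a\leq K+1\,,\qquad a\leq a_1+2\Lambda\,,\qquad
  \Psi\geq\eps a-3\eta\qquad\text{on }\Omega\,.
\end{equation}
On $\Omega$ we also have $y_j\leq e^{2\Lambda}$ for all $j$, and
\begin{equation}\label{eq:deep}
  \abs{\xi_j}\leq e^{-c_1T}\quad(2\leq j\leq n)\,,\qquad
  c_1=(e^{-\Lambda}-e^{-2\Lambda})e^{-K}>0\,.
\end{equation}
Consequently, for large $T$, the closure $\bar\Omega$ is a compact
subset of $N$ on which $\zeta\xi_2\dotsm\xi_n\neq0$.

\subsection{Gluing}

Consider the three functions
\begin{equation*}
  \psi_1=12\eta\chi\ \text{ on }X\,,\qquad
  \psi_2=p\log\abs\xi\ \text{ on }U\,,\qquad
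  \psi_3=\Psi-\Phi-h-6\eta\ \text{ on }N\,.
\end{equation*}
Each is continuous with values in $[-\infty,\infty)$. Where it is
finite, it is smooth and satisfies $\omega_{\psi_i}>0$; in particular
$\omega_{\psi_3}=\ddc\Psi$. Fix $p>0$ so small that $\psi_2\leq\eta$
on $U$, and $\psi_2\geq-\eta$ where $\abs\xi\geq\kappa/2$. From
\eqref{eq:close}, \eqref{eq:upper} and~\eqref{eq:lower} we get
\begin{equation}\label{eq:psi3}
  \psi_3\leq-2\eta\ \text{ on }N\,,\qquad
  \psi_3\leq-14\eta\ \text{ where }\eps a\geq R+12\eta\,,\qquad
  \psi_3\geq-10\eta\ \text{ on }\Omega\,.
\end{equation}
Define
\begin{equation*}
  \psi=
  \begin{cases}
    M_{\eta/4}(\psi_1,\psi_2,\psi_3)&\text{on }N\,,\\
    M_{\eta/4}(\psi_1,\psi_2)&\text{on }U\setminus N\,,\\
    \psi_1&\text{on }X\setminus U\,.
  \end{cases}
\end{equation*}
Near a point of $U\cap\partial N$ we have either $\abs\xi>\kappa/2$ or
$\eps a>R+12\eta$. In both cases \eqref{eq:psi3} allows us to delete
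the argument $\psi_3$. Where $\chi=1$ we may delete both $\psi_2$ and
$\psi_3$, so $\psi=12\eta$ outside a compact subset of $U$. Since
$\psi_1\geq-12\eta$, each of $\psi_2,\psi_3$ may also be deleted near
its poles. Hence $\psi\in\cH(\omega)$ and $\abs\psi\leq13\eta$, which
proves assertion~1 of Proposition~\ref{prop:key}.

On $\Omega$ we have $\psi_1=-12\eta$, and for large $T$ also
$\psi_2\leq-12\eta$, by~\eqref{eq:deep}. Thus $\psi=\psi_3$ there, and
\begin{equation}\label{eq:poincare}
  \omega_\psi=\ddc\Psi\quad\text{on }\Omega\,.
\end{equation}

\subsection{The barrier}

On $\bar\Omega$ set
\begin{equation*}
  b=\frac1{\Lambda^2}\Bigl(\sum_{j=2}^n(a_j-a_1)^2+4n(K-a_1)\Bigr)
  +e^{-\Lambda}y_1+\frac{h+C_0+1}{R}\,.
\end{equation*}

\begin{lemma}\label{lem:barrier}
  For large $T$ the function $b$ has the following properties.
  \begin{enumerate}
  \item $H+Ab\geq g_+$ on $\partial\Omega$.
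  \item $H+Ab<g_-$ at some point of $\Omega$.
  \item $\ddc(H+Ab)\wedge\omega_\psi^{n-1}\leq-k\,dV$ on $\Omega$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By~\eqref{eq:close} we have $\abs{h-\eps a}\leq C_0$. So the three
  summands of $b$ are nonnegative, and the third is at least
  $(\eps a+1)/R$. At boundary points with $z_1\in\partial\Sigma_0$,
  assertion~1 follows from~\eqref{eq:H}. At any other boundary point,
  either $\abs{a_j-a_1}=\Lambda$ for some $j$, or $a_1=-\Lambda$, or
  $a_1=K$. Accordingly the first, the second, or the third summand is
  at least $1$; in the last case we use $a\geq a_1-\log2$. Then
  assertion~1 follows from the definition of $A$.

  Take a point with $\zeta=1/e$ and $y_j=y_1$ for all $j$. Since
  $B(1/e)=0$, for large $T$ it lies in
  $D_{2\kappa}\times D_\kappa^{n-1}$. It has $1<y_1<2$, so it belongs
  to $\Omega$. At this point $\eps a\leq1$, and
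  \begin{equation*}
    Ab\leq A\Bigl(\frac{4n(K+1)}{\Lambda^2}+2e^{-\Lambda}\Bigr)
    +\frac{2A(C_0+1)}{R}<\frac m2
  \end{equation*}
  by~\eqref{eq:eps} and the choice of $R$. Assertion~2 follows
  from~\eqref{eq:start}.

  For a smooth function $u$, let $Lu$ be the sum of the diagonal
  coefficients of $\partial\bar\partial u$ in the coframe
  $\partial a_1,\dots,\partial a_n$. By \eqref{eq:coframe}
  and~\eqref{eq:poincare}, on $\Omega$ we have
  \begin{equation*}
    \ddc u\wedge\omega_\psi^{n-1}=\eps^{-1}(Lu)\,\omega_\psi^n\,,
    \qquad La_j=1\,,\qquad
    L\bigl((a_j-a_1)^2\bigr)=4\quad(j\geq2)\,.
  \end{equation*}
  The functions $H$, $y_1$ and $h$ are pluriharmonic. Hence
  $Lb=-4/\Lambda^2$ and
  \begin{equation*}
    \ddc(H+Ab)\wedge\omega_\psi^{n-1}=-4A\sqrt\eps\;\omega_\psi^n\,.
  \end{equation*}
  Finally,
  \begin{equation*}
    \partial a_1\wedge\dots\wedge\partial a_n
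    =\frac{d\zeta\wedge d\xi_2\wedge\dots\wedge d\xi_n}
    {2^n\,T^{n-1}\,\zeta\xi_2\dotsm\xi_n\;y_1\dotsm y_n}\,.
  \end{equation*}
  Together with~\eqref{eq:deep} and $y_j\leq e^{2\Lambda}$, this gives
  $\omega_\psi^n\geq c_2\,(e^{c_1T}/T)^{2n-2}\,dV$ on $\Omega$, where
  $c_2>0$ is independent of $T$. Assertion~3 follows for large $T$.
\end{proof}

We can now finish the proof of Proposition~\ref{prop:key}. Suppose $w$
satisfies~\eqref{eq:forbidden}. By assertion~3 of the lemma, $w-H-Ab$
is subharmonic on $\Omega$, in the sense of distributions, for the
smooth K\"ahler metric $\omega_\psi$. It is bounded above a.e.\ by the
continuous function $g_+-H-Ab$, which is nonpositive on
$\partial\Omega$. The maximum principle gives $w\leq H+Ab$ a.e.\ on
$\Omega$. By continuity $g_-\leq H+Ab$ everywhere on $\Omega$,
contrary to assertion~2. \qed

\section{Generic continuous potentials}\label{sec:generic}

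Fix a K\"ahler form $\omega$ with class $\alpha$. Let $F\in\fF$ have
radius $r$, and let $k$ be a positive integer. Let $g_\pm$ be
polynomials with rational coefficients in the real coordinates of
$\CC^n$, satisfying~\eqref{eq:violate}. Denote by $E(F,g_-,g_+,k)$ the
set of $\psi\in\cC(\omega)$ for which \eqref{eq:forbidden} has a
solution $w=v_1-v_2$, with $v_1,v_2$ psh on $P_r$ and
$\abs{v_i}\leq k$.

\begin{definition}
  The set $\cG\subset\cC(\omega)$ of \emph{generic potentials} is the
  complement of the union of the countably many sets $E(F,g_-,g_+,k)$.
\end{definition}

\begin{proposition}\label{prop:baire}
  $\cG$ is a dense $G_\delta$ subset of $\cC(\omega)$. It contains
  functions $\psi$ for which $\omega_\psi^n$ is absolutely continuous
  with respect to $\omega^n$.
\end{proposition}
\begin{proof}
  Let $E=E(F,g_-,g_+,k)$. Suppose $\psi_j\in E$ converge uniformly to
  $\psi$, and let $v_{1,j}$, $v_{2,j}$ be the corresponding psh
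  functions. Along a subsequence they converge, in
  $L^1_{\mathrm{loc}}$ and a.e., to psh functions $v_1,v_2$ bounded by
  $k$. The closed positive currents $\ddc v_{i,j}$ converge weakly,
  and the continuous potentials of $F^*\omega_{\psi_j}$ converge
  uniformly. By \cite[III.3.6]{Dem},
  $\ddc v_{i,j}\wedge F^*\omega_{\psi_j}^{n-1}$ converges weakly to
  $\ddc v_i\wedge F^*\omega_\psi^{n-1}$. Thus $E$ is closed.

  Given $\phi\in\cH(\omega)$ and $\delta>0$, apply
  Proposition~\ref{prop:key} to the K\"ahler form $\omega_\phi$. We
  obtain $\phi+\psi\in\cH(\omega)\setminus E$ with $\abs\psi<\delta$.
  So $E$ is nowhere dense, and the first assertion follows from
  Baire's theorem.

  For the second, let $\widehat\cH$ be the closure in
  $C^0(X)\times L^1(X)$ of the set of pairs
  $(\phi,\omega_\phi^n/\omega^n)$ with $\phi\in\cH(\omega)$. Every
  $(\psi,g)\in\widehat\cH$ satisfies $\psi\in\cC(\omega)$ and
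  $\omega_\psi^n=g\,\omega^n$. In the perturbation above, the measures
  $\omega_{\phi+\psi}^n$ and $\omega_\phi^n$ have the same total mass
  and agree off a set of $\omega_\phi^n$-measure less than $\delta$.
  Their densities are therefore $2\delta$-close in $L^1$. So the
  preimage of each $E$ in $\widehat\cH$ is closed and nowhere dense,
  and Baire's theorem applies again.
\end{proof}

\begin{theorem}\label{thm:linear}
  Let $\psi\in\cG$. Let $V\subset X$ be open, let $\gamma$ be a smooth
  closed real $(1,1)$-form on $V$, and let $w$ be a difference of two
  bounded quasi-psh functions on $V$. Assume that
  \begin{equation*}
    (\gamma+\ddc w)\wedge\omega_\psi^{n-1}\geq-C\,\omega^n
  \end{equation*}
  for some constant $C$. Then for every disc $f$ with
  $f(\bar D)\subset V$ we have
  \begin{equation}\label{eq:disc}
    w_*(f(0))\leq\langle w^*\rangle_f+I_f(\gamma)\,.
  \end{equation}
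\end{theorem}
\begin{proof}
  By semicontinuity and Fatou's lemma, \eqref{eq:disc} is preserved
  when discs converge uniformly on some $\bar D_r$ with $r>1$. By
  Lemma~\ref{lem:charts} we may thus assume that $f$ is the axis of a
  chart $F\in\fF$ with $F(\bar P_r)\subset V$.

  Write $F^*\gamma=\ddc\Gamma$ near $\bar P_r$. Adding the same large
  multiple of $\abs z^2$ to both terms, we see that $w\circ F+\Gamma$
  is a difference of two bounded psh functions on $P_r$. It satisfies
  the second inequality in~\eqref{eq:forbidden} for large $k$.

  Suppose \eqref{eq:disc} fails. By Jensen's formula,
  \eqref{eq:violate} then holds for the pair $w_*\circ F+\Gamma$,
  $w^*\circ F+\Gamma$. On $\bar P_r$ the first function is an
  increasing limit of continuous functions, and the second is a
  decreasing one. So \eqref{eq:violate} also holds for some rational
  polynomials $g_\pm$ with $g_-\leq w\circ F+\Gamma\leq g_+$. This
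  means that $\psi\in E(F,g_-,g_+,k)$ for large $k$, which is
  impossible.
\end{proof}

\section{Dependence on the K\"ahler class}\label{sec:class}

\subsection{Reminder on mixed Monge--Amp\`ere measures}

We need the following inequality of Dinew \cite{Dinew-m}. Let $\mu$ be
a positive measure vanishing on pluripolar sets, and let
$u_1,\dots,u_n$ be bounded psh functions on a ball with
$(\ddc u_i)^n\geq\mu$ for every $i$. Then
$\ddc u_1\wedge\dots\wedge\ddc u_n\geq\mu$.

In particular, let $\psi\in\cC(\omega)$ and let $S$ be a closed
positive $(1,1)$-current with locally bounded potentials. Taking
$\mu=\omega_\psi^n$, we obtain
\begin{equation}\label{eq:mixed}
  S^n\geq\omega_\psi^n\quad\Longrightarrow\quad
  (S-\omega_\psi)\wedge\omega_\psi^{n-1}\geq0\,.
\end{equation}

\subsection{Bounded potentials}

\begin{theorem}\label{thm:order}
  Let $\psi\in\cG$. For every real $(1,1)$-class $\beta$ on $X$ the
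  following are equivalent:
  \begin{enumerate}
  \item $\beta$ contains a closed positive current $S$ with bounded
    potentials such that $S^n\geq\omega_\psi^n$;
  \item $\beta-\alpha$ contains a closed positive current with bounded
    potentials.
  \end{enumerate}
\end{theorem}
\begin{proof}
  If $S'$ is as in~2, then $S=\omega_\psi+S'$ is as in~1.

  Conversely, write $S=\theta+\ddc u$, with $\theta$ smooth and $u$
  bounded and $\theta$-psh. By~\eqref{eq:mixed},
  Theorem~\ref{thm:linear} applies on $V=X$ to $\gamma=\theta-\omega$
  and $w=u-\psi$. It gives $I_f(\theta-\omega)\geq\inf w-\sup w$ for
  every disc $f$. Now use Lemma~\ref{lem:positivity}.
\end{proof}

\begin{theorem}\label{thm:class}
  Let $X$ be a compact connected K\"ahler manifold of dimension
  $n\geq2$, and let $\omega$ be a K\"ahler form with class $\alpha$.
  For every $\psi\in\cG$, the measure
  $\mu=\omega_\psi^n/\alpha^n\in\cM_c(\alpha)$ has an unbounded
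  potential in every K\"ahler class $\beta$ not proportional to
  $\alpha$. In particular \eqref{eq:main} holds.
\end{theorem}
\begin{proof}
  Suppose $\mu\in\cM_b(\beta)$, and rescale $\beta$ so that
  $\beta^n=\alpha^n$. Then $\beta$ contains a positive current $S$
  with bounded potentials and $S^n=\omega_\psi^n$. By
  Theorem~\ref{thm:order} there is a positive current
  $S'\in\beta-\alpha$. For a K\"ahler form $\theta\in\beta$ we have
  \begin{equation*}
    0=\beta^n-\alpha^n
    =\int_XS'\wedge\sum_{j=0}^{n-1}\theta^j\wedge\omega^{n-1-j}\,.
  \end{equation*}
  Hence $S'=0$ and $\beta=\alpha$.
\end{proof}

By Proposition~\ref{prop:baire}, the measure in
Theorem~\ref{thm:class} can be taken to have an $L^1$ density.

\section{Local rigidity}\label{sec:local}

\begin{theorem}\label{thm:local}
  Let $\psi\in\cG$, and let $S$ be a closed positive $(1,1)$-current
  with continuous local potentials on an open set $V\subset X$.
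  \begin{enumerate}
  \item If $S^n\geq\omega_\psi^n$ on $V$, then $S\geq\omega_\psi$ on
    $V$.
  \item If $\omega_\psi^n\leq S^n\leq\omega_\psi^n+C\omega^n$ on $V$
    for some constant $C$, then $S=\omega_\psi$ on $V$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Both assertions are local, so we may write $S-\omega_\psi=\ddc w$,
  where $w$ is a difference of two bounded continuous psh functions.
  By \eqref{eq:mixed} and Theorem~\ref{thm:linear} with $\gamma=0$,
  the function $w$ satisfies the sub-mean value inequality on every
  disc. So it is psh, which is assertion~1.

  In case~2 we can therefore expand $S^n=(\omega_\psi+\ddc w)^n$ into
  positive terms, and we obtain
  \begin{equation*}
    n\,\ddc w\wedge\omega_\psi^{n-1}\leq S^n-\omega_\psi^n
    \leq C\omega^n\,.
  \end{equation*}
  Theorem~\ref{thm:linear} now applies to $-w$ as well. Thus $w$ is
  pluriharmonic.
\end{proof}

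\begin{corollary}\label{cor:convex}
  Let $\mu=\omega_\psi^n/\alpha^n$ with $\psi\in\cG$, and let
  $\mu_0=\omega^n/\alpha^n$. For $0<t<1$, the measure
  $(1-t)\mu+t\mu_0$ is not the Monge--Amp\`ere measure of a continuous
  psh function on any nonempty open subset of $X$. In particular
  $\cM_c(\alpha)$ is not convex, and
  \textup{\cite[Conjecture~3.2.1]{Zhang}} fails for every ample line
  bundle on every smooth complex projective variety of dimension at
  least two.
\end{corollary}
\begin{proof}
  Otherwise, after rescaling, we would have a current $S$ with
  continuous potentials on some open set, such that
  $S^n=\omega_\psi^n+\frac t{1-t}\omega^n$. Theorem~\ref{thm:local}
  would give $S=\omega_\psi$, which is absurd. Both $\mu$ and $\mu_0$
  lie in $\cM_c(\alpha)$, and the set predicted by the conjecture is
  convex.
\end{proof}

\begin{remark}
  Continuity cannot be replaced by boundedness in assertion~2 of
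  Theorem~\ref{thm:local}. Let $v_0$ be a potential of $\omega_\psi$
  near a closed coordinate ball. By the subsolution theorem
  \cite{K95}, the equation $(\ddc v)^n=\omega_\psi^n$ has a bounded
  psh solution on the ball for arbitrary continuous boundary values.
  Theorem~\ref{thm:local} says that this solution is continuous only
  when $v-v_0$ is pluriharmonic. The obstruction to boundedness in
  Theorem~\ref{thm:class} is therefore a global one.
\end{remark}

\begin{remark}
  We have treated only the complex case of Zhang's conjecture. We also
  do not decide whether the larger set $\cM_b(\alpha)$ is convex.
\end{remark}

\end{document}
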